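\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\gh}{g_{hyp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\rr}{\mathfrak{r}}

\title[Transverse Regularity of Minimal Surface Foliations]{Absolute Continuity and Differentiability of Minimal Surface Foliations in Negatively Curved 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the metric on a closed hyperbolic 3-manifold is deformed, the totally geodesic foliation of its Grassmann bundle deforms to a topologically conjugate foliation by minimal surfaces. For geodesics the analogous conjugacy is generically singular. We prove that for minimal surfaces it is absolutely continuous, under an explicit condition that holds in a neighborhood of the hyperbolic metric. The limiting distribution of closed minimal surfaces is then in the Lebesgue class. For arithmetic manifolds, we show that the conjugacy can be chosen $C^1$ for all nearby metrics exactly when there is no closed totally geodesic surface. In that case the foliation is smooth only in constant curvature.
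\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}
Throughout, $M$ is a closed oriented 3-manifold with a hyperbolic metric $\gh$. Gromov's geodesic rigidity theorem \cite{Gro00} and the theory of equilibrium states \cite{BR} together give the following.

\begin{thm}\label{geodesic}
Let $g$ be a negatively curved metric on $M$. There is a homeomorphism of unit tangent bundles, homotopic to the identity, that takes geodesics of $\gh$ to geodesics of $g$. It makes the two transverse Liouville measures mutually singular, unless every closed geodesic of $g$ has the same unstable Jacobian as the homotopic geodesic of $\gh$.
\end{thm}

A small change of curvature along one closed geodesic therefore makes the conjugacy singular. We show that minimal surfaces behave in the opposite way.

Let $B$ be the bundle of cooriented tangent planes to $M$, a double cover of $Gr_2(M)$. Let $\F$ be its foliation by lifts of totally geodesic planes of $\gh$.

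\begin{defn}
A \emph{minimal foliation} for a metric $g$ is a foliation $\F_g$ of $B$ by lifts of immersed $g$-minimal surfaces that admits a \emph{conjugacy}. This is a homeomorphism $\Phi$ of $B$, homotopic to the identity, that maps leaves of $\F$ diffeomorphically to leaves of $\F_g$ and whose leafwise derivatives of all orders are continuous on $B$. The foliation is \emph{$\epsilon$-subordinate} if on every leaf
\[
|A|^2+\Ric(\nu,\nu)\le-\epsilon,
\]
where $\nu$ is the unit normal and $A$ is the second fundamental form.
\end{defn}

Building on \cite{Gro91}, Lowe \cite{Lowe} constructed such foliations along every smooth path of negatively curved metrics starting at $\gh$, up to the time when $\epsilon$ reaches zero. Push forward the transverse Haar measure of $\F$ by $\Phi$, and multiply it by the $g$-area of the leaves. After normalization this is a probability measure $\mu_g$ on $B$, which does not depend on how $\Phi$ parametrizes the leaves. Lowe proved that $\mu_g$ describes the distribution of large closed minimal surfaces. He asked what can be said about it, noting that the answer depends on the regularity of $\Phi$ transverse to the leaves. He also asked whether the situation resembles that of Alvarez's foliated bundles \cite{Alv}, where the natural measures are mutually singular except in constant curvature.

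To state our answer, let $\Lambda=\Lambda(g)$ be the infimum of the numbers $\Lambda'$ such that $d_{\gh}-\Lambda' d_g$ is bounded above on the universal cover. For example, $\Lambda\le 1$ if $g\ge\gh$. The ratio $\epsilon/\Lambda^2$ is scale invariant, and for $\gh$ it equals $2$.

\begin{thm}\label{main}
Let $\F_g$ be an $\epsilon$-subordinate minimal foliation with $\epsilon>0$, and put $s_0=\min\{\sqrt\epsilon/\Lambda,\,3/2\}$.
\begin{enumerate}
\item For each $0<s<s_0$, the conjugacy can be chosen in the Sobolev space $H^s$.
\item If $\epsilon>\Lambda^2$, then $\mu_g$ is absolutely continuous with respect to Lebesgue measure.
\item If $\epsilon>\frac{49}{36}\Lambda^2$, then the conjugacy can be chosen in $W^{1,p}$ for some $p>3$, and $\mu_g$ is equivalent to Lebesgue measure.
\end{enumerate}
\end{thm}

The hypothesis of (3) holds for all $g$ in a neighborhood of $\gh$, but the theorem has no closeness assumption. Along Lowe's paths it applies for as long as $\epsilon/\Lambda^2$ stays above the stated threshold. We do not know whether (2) holds for every $\epsilon>0$.

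\begin{rem}
The Jacobi operator of a totally geodesic $k$-plane in hyperbolic space is $\Delta-k$, so the ratio corresponding to $\epsilon/\Lambda^2$ is $k$. Geodesics lie exactly on the threshold in (2).
\end{rem}

\subsection{Differentiable Stability}
Near the hyperbolic metric much more can be true.

\begin{thm}\label{diff}
Suppose that $M$ is arithmetic and contains no closed immersed totally geodesic surface. Then there is $\alpha>0$ such that the following hold for all $g$ in a $C^\infty$ neighborhood of $\gh$.
\begin{enumerate}
\item The conjugacy can be chosen to be a $C^{1+\alpha}$ diffeomorphism. In particular $\mu_g$ has a positive H\"older continuous density.
\item If the tangent distribution of $\F_g$ is $C^5$, then $g$ has constant curvature.
\end{enumerate}
\end{thm}

There are infinitely many such manifolds; see \cite{MR}. Arithmeticity is used only to quote the effective equidistribution theorem of Lindenstrauss--Mohammadi--Wang \cite{LMW}. Part (2) shows that the product charts of \cite{Lowe} are in general smooth only along the leaves. The assumption on closed surfaces is necessary.

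\begin{thm}\label{obstruction}
If $M$ contains a closed immersed totally geodesic surface, then there are metrics $g$ arbitrarily $C^\infty$-close to $\gh$ for which no $C^1$ diffeomorphism homotopic to the identity takes $\F$ to $\F_g$.
\end{thm}

\subsection{Applications}
Theorem \ref{main} gives an analogue of Liouville's theorem for minimal surfaces: there is an invariant measure in the Lebesgue class.

\begin{cor}\label{applications}
Under the hypothesis of Theorem \ref{main}(3), every Borel union of leaves of $\F_g$ has zero or full Lebesgue measure.

Suppose also that $\F_g$ is obtained by Lowe's construction. Let $\Sigma_n$ be closed $\gh$-minimal surfaces that equidistribute in $B$, with areas tending to infinity and with limit sets $K_n$-quasicircles, $K_n\to1$. Then the homotopic $g$-minimal surfaces equidistribute with respect to a measure whose Lebesgue density is positive almost everywhere.
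\end{cor}

This follows at once from Theorem \ref{main}(3), the ergodicity of $\F$, and the theorem of \cite{Lowe} identifying the limit with $\mu_g$. Such sequences are furnished by the Kahn--Markovic construction \cite{KM}; see \cite{MN}.

\subsection{Related Work}
The study of minimal surfaces in variable curvature through homogeneous dynamics began with Calegari--Marques--Neves \cite{CMN}. Recent work of Alvarez--Lefeuvre--Lowe--Smith \cite{ALLS1,ALLS2} treats families of minimal disks in the ball and boundary area rigidity. To our knowledge, absolute continuity of $\mu_g$ was not previously known on any open set of metrics.

Theorem \ref{diff} parallels the results of Hurder--Katok \cite{HK} and Ghys \cite{Ghys} for negatively curved surfaces, whose weak stable foliations are always $C^{1+\alpha}$ and are smooth only in constant curvature. Automatic absolute continuity is familiar from higher rank abelian actions \cite{KK}.

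Our estimates use the exponential weights of Agmon \cite{Agmon}. Placing a dynamically defined weight in the symbol of a Sobolev norm is an idea from the microlocal theory of Anosov flows \cite{FS}. The argument of Section \ref{smooth} is in the spirit of Guillemin--Kazhdan \cite{GK}.

\section{Outline and Notation}

Section \ref{sobolev} proves Theorem \ref{main}(1), together with a H\"older estimate. Section \ref{ac} deduces parts (2) and (3). Sections \ref{c1} and \ref{smooth} prove the two parts of Theorem \ref{diff}, and Section \ref{examples} proves Theorem \ref{obstruction}.

Write $M=\Gamma\backslash\mathbb{H}^3$, $G=PSL(2,\mathbb{C})$, $H=PSL(2,\mathbb{R})$ and $Y=\Gamma\backslash G$. Then $B=Y/SO(2)$, and the leaves of $\F$ are the projections of $H$-orbits. Let $\tilde B=G/SO(2)$. Its leaves are copies of $\mathbb{H}^2=H/SO(2)$, and its leaf space is $\mathcal{C}=G/H$.

We have $\mathfrak g=\mathfrak h\oplus\rr$ with $\rr=i\mathfrak h\cong\mathbb{R}^{2,1}$. Let $o$ be the basepoint of $\mathbb{H}^2$, let $D_r$ be the hyperbolic disk of radius $r$ about $o$, and put $|h|=d(o,ho)$ for $h\in H$. Fix an $SO(2)$-invariant Euclidean norm on $\rr$ with $\|\Ad(h)\|\le e^{|h|}$. Nearby leaves diverge according to
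\begin{equation}\label{diverge}
ye^{\xi}h=yh\,e^{\Ad(h^{-1})\xi},\qquad y\in Y,\ \xi\in\rr,\ h\in H .
\end{equation}
For a function $u$ on $B$, we write $du$ for its differential \emph{along the leaves} of $\F$, and $\jj u=(u,du)$. The norm of $H^s(B)$, which involves all directions, is $\|\cdot\|_s$.

\section{Sobolev Regularity of the Conjugacy}\label{sobolev}

\subsection{Outline}
We write the leaves as small graphs over a smooth approximation. The graph function solves an equation that is elliptic only along the leaves. A transverse frequency grows along a leaf at rate at most $\Lambda$, and the potential of the Jacobi operator is at least $\epsilon$. The potential therefore absorbs the cost of $s$ transverse derivatives when $s^2\Lambda^2<\epsilon$.

\subsection{The Graph Equation}
Let $\varphi:B\to M$ be $\Phi$ followed by the projection. Mollifying in foliation charts gives smooth maps $\psi:B\to M$ that converge to $\varphi$ together with their leafwise derivatives. Constants denoted $C$ are independent of $\psi$, once it is close to $\varphi$. Constants denoted $C_\psi$ may depend on its transverse derivatives.

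Give the leaves of $\F$ the metric $\psi^*g$, with distance $d_\psi$. Integrals over $B$ are taken with respect to its area form times the transverse Haar measure, so we may integrate by parts along leaves. The lift of $\psi$ is at bounded distance from the projection. Hence for each $\Lambda'>\Lambda$, on the leaves of $\tilde B$,
\begin{equation}\label{dilation}
d_{hyp}\le\Lambda' d_\psi+C .
\end{equation}
The same holds with $\varphi$ in place of $\psi$.

Let $n$ be the unit normal to $\psi$. By nearest point projection, the minimal leaves can be reparametrized as $\exp_\psi(Fn)$. The function $F$ and its leafwise derivatives are continuous on $B$ and tend to zero as $\psi\to\varphi$. The tangent planes of this parametrization give a new conjugacy
\begin{equation}\label{theta}
\Phi(y)=\Theta(y,\jj F(y)),\qquad \Theta\text{ smooth}.
\end{equation}

The area element of the graph of $u$ is that of $\psi$ multiplied by
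\[
1+H_\psi u+\tfrac12\big(|du|^2+V_\psi u^2\big)+O(|\jj u|^3),
\]
where $H_\psi$ is the mean curvature and $V_\psi=H_\psi^2-|A_\psi|^2-\Ric(n,n)$. As $\psi\to\varphi$, $H_\psi$ tends to zero with its leafwise derivatives, and $V_\psi\ge\epsilon-o(1)$. Put
\[
L=-\Delta+V_\psi,\qquad Q(u,\chi)=\int\langle du,d\chi\rangle+V_\psi u\chi .
\]
We write $Lu=\jj^*e$ when $Q(u,\chi)=\int\langle e,\jj\chi\rangle$ for all test functions $\chi$. The minimal surface equation becomes
\begin{equation}\label{graph}
LF=\jj^*f(y,\jj F),
\end{equation}
where $f(y,U)$ is smooth, $f(y,0)=(-H_\psi,0)$, $|\partial_Uf|\le C|U|$ and $|\partial_U^2f|\le C$. The $U$-derivatives and leafwise derivatives of $f$ of any fixed order are bounded independently of $\psi$.

\begin{lem}\label{iteration}
Let $\eta>0$ be small, and let $\psi$ be sufficiently close to $\varphi$. Put $u_0=0$, and let $u_{i+1}$ be the bounded solution of $Lu_{i+1}=\jj^*f(y,\jj u_i)$. Then $\jj u_i$ is continuous, $|\jj u_i|\le\eta$, and $\jj u_i\to\jj F$ uniformly.
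\end{lem}

\begin{proof}
Let $[\cdot]$ be the supremum over all leaves of the $C^{0,1/2}$ norm. On each leaf of $\tilde B$ the equation $Lu=\jj^*e$ has a unique bounded solution, and $[\jj u]\le C[e]$. Indeed, subtracting local solutions patched by a partition of unity makes the right side a bounded function. The maximum principle, with $V_\psi\ge\epsilon/2$, and the Schauder estimates then apply. By uniqueness and Arzel\`a--Ascoli, $\jj u$ is continuous on $B$ if $e$ is.

For $[U],[U']\le\eta$ we have $[f(\cdot,U)-f(\cdot,U')]\le C\eta[U-U']$. So for small $\eta$, and $[H_\psi]$ much smaller than $\eta$, the iteration is a contraction of the ball $[\jj u]\le\eta$. This ball contains the fixed point $F$.
\end{proof}

\subsection{A Weight on the Conormal Bundle}
Along the leaf of $\tilde B$ labeled by $c\in\mathcal C$, the conormal bundle $N^*\F$ is the constant space $T_c^*\mathcal C$. For a function $\omega$ on $N^*\F$, let $D\omega$ be its differential along the leaf with the covector held fixed. In a foliation chart $(z,c)$ with dual variables $(\zeta,\xi)$, we have $N^*\F=\{\zeta=0\}$ and $D=\partial_z$.

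\begin{lem}\label{weight}
For each $\Lambda'>\Lambda$ there is a smooth function $\omega$ on $N^*\F\setminus0$ such that $\omega(a\xi)=\omega(\xi)+\log a$ for $a>0$, and $|D\omega|<\Lambda'$ in the metric $\varphi^*g$.
\end{lem}

\begin{proof}
The norm on $\rr$ gives a norm $|\xi|_y$ on $T_c^*\mathcal C$ for each point $y$ of the leaf. By \eqref{diverge}, $y\mapsto\log|\xi|_y$ is 1-Lipschitz for $d_{hyp}$. Choose $\Lambda<\Lambda_1<\Lambda'$ and set
\[
\omega_0(y,\xi)=\inf_{y'}\big(\log|\xi|_{y'}+\Lambda_1d_\varphi(y,y')\big),
\]
where $y'$ ranges over the leaf of $\tilde B$ through $y$. By \eqref{dilation}, only points within a fixed distance of $y$ compete in the infimum. Thus $\omega_0$ is continuous, $\Gamma$-invariant, and $\Lambda_1$-Lipschitz along leaves. The difference $\omega_0-\log|\xi|_y$ is a function on the compact sphere bundle of $N^*\F$. Mollify it in foliation charts and patch by a partition of unity. This increases the leafwise Lipschitz constant of $\omega_0$ by an arbitrarily small amount.
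\end{proof}

\subsection{The Linear Estimate}
Fix $0<s<s_0$.

\begin{prop}\label{linear}
Let $\psi$ be close to $\varphi$. If $e\in H^s$, the unique solution of $Lu=\jj^*e$ with $\jj u\in L^2(B)$ satisfies
\begin{equation}\label{linest}
\|\jj u\|_s\le C\|e\|_s+C_\psi\|e\|_0 .
\end{equation}
\end{prop}

\begin{proof}
Choose $\Lambda'>\Lambda$ with $s^2\Lambda'^2<\epsilon$, and let $\omega$ be given by Lemma \ref{weight}. Extend $e^{s\omega}$ to a smooth positive function $t$ on $T^*B\setminus0$, homogeneous of degree $s$. Let $T$ be an invertible pseudodifferential operator with scalar principal symbol $t$, acting on functions and on sections of $T^*\F$. It is chosen independently of $\psi$.

In a foliation chart the symbol of $d$ is $i\zeta$. Hence $dT-Td$ has order $s$, and on $\{\zeta=0\}$ its principal symbol is $\partial_zt=st\,D\omega$. A symbol that vanishes on $\{\zeta=0\}$ is a combination of the $\zeta_i$ with coefficients of one lower order. Therefore
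\begin{equation}\label{commutator}
dT=Td+ST+Rd+R',
\end{equation}
where $R,R'$ have order $s-1$, and $S$ has order zero with principal symbol extending $sD\omega$. We choose the extension to have norm less than $s\Lambda'$ everywhere. The adjoint $T^*$ has the same principal symbol as $T$, so likewise
\begin{equation}\label{commutator2}
dT^*=T^*d+T^*S+R_1d+R_1' ,
\end{equation}
with $R_1,R_1'$ of order $s-1$.

Assume first that $e$ is smooth. Let $\Delta_B\ge0$ be a Laplacian on all of $B$, self-adjoint for our measure. For $\delta>0$ let $u$ be the smooth solution of the elliptic equation $(L+\delta\Delta_B)u=\jj^*e$. Put $v=Tu$ and $E=\|\jj u\|_{s-1}+\|e\|_{s-1}$, and test the equation with $T^*v$. Below, $\|\cdot\|$ is the $L^2$ norm and $\mathcal E$ denotes terms bounded by $C_\psi(E\|\jj v\|+E^2)$.

By \eqref{commutator} and \eqref{commutator2},
\[
\operatorname{Re}\langle du,dT^*v\rangle=\operatorname{Re}\langle dv-Sv,\,dv+Sv\rangle+\mathcal E=\|dv\|^2-\|Sv\|^2+\mathcal E .
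\]
G\aa rding's inequality gives $\|Sv\|^2\le s^2\Lambda'^2\|v\|^2+\mathcal E$. Applied to $T\Delta_BT^{-1}$, it also gives $\operatorname{Re}\langle\Delta_Bu,T^*v\rangle\ge-C_\psi\|v\|^2$. Finally,
\[
\langle V_\psi u,T^*v\rangle=\langle V_\psi v,v\rangle+\mathcal E,\qquad
|\langle e,\jj T^*v\rangle|\le C\|e\|_s\|\jj v\|+\mathcal E .
\]
Combining these,
\[
\|dv\|^2+\big(\inf V_\psi-s^2\Lambda'^2-C_\psi\delta\big)\|v\|^2\le C\|e\|_s\|\jj v\|+\mathcal E .
\]
For small $\delta$ the coefficient of $\|v\|^2$ is bounded below by a positive constant independent of $\psi$. It follows that $\|\jj u\|_s\le C\|e\|_s+C_\psi E$. Interpolate the $H^{s-1}$ norms between $H^s$ and $L^2$, and use the energy estimate $\|\jj u\|_0\le C\|e\|_0$. This proves \eqref{linest} uniformly in $\delta$.

Now take a weak limit as $\delta\to0$, and approximate a general $e$ by smooth sections. For uniqueness, smooth functions are dense in $\{u:\jj u\in L^2\}$ by Friedrichs' lemma. So a solution of $Lu=0$ in this space satisfies $Q(u,u)=0$.
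\end{proof}

\subsection{The Nonlinear Estimate}

\begin{prop}\label{Hs}
If $\psi$ is sufficiently close to $\varphi$, then $\jj F\in H^s(B)$.
\end{prop}

\begin{proof}
We claim that if $U\in H^s$ and $|U|\le\eta$, then
\begin{equation}\label{moser}
\|f(\cdot,U)\|_s\le C\eta\|U\|_s+C_\psi .
\end{equation}
In charts put $\delta_a^2U(y)=U(y+a)-2U(y)+U(y-a)$. Since $0<s<2$, the square of the $H^s$ norm is equivalent to $\|U\|_0^2+\int_{|a|\le1}|a|^{-5-2s}\|\delta_a^2U\|_0^2\,da$. By Taylor's formula,
\[
|\delta_a^2f(\cdot,U)|\le C\eta|\delta_a^2U|+C\sum_\pm|U(y\pm a)-U(y)|^2+C_\psi|a|^2 .
\]
The middle terms contribute $C\|U\|^2_{W^{s/2,4}}$. This is at most $C\|U\|_{L^\infty}\|U\|_s$ by the Gagliardo--Nirenberg inequality \cite{BM}, which proves \eqref{moser}.

The functions $u_i$ of Lemma \ref{iteration} are the solutions considered in Proposition \ref{linear}, by uniqueness. Hence $\|\jj u_{i+1}\|_s\le C\eta\|\jj u_i\|_s+C_\psi$. Choose first $\eta$ with $C\eta\le1/2$, and then $\psi$. The $\jj u_i$ are bounded in $H^s$, so their limit $\jj F$ lies in $H^s$.
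\end{proof}

By \eqref{theta} and the same composition estimate, $\Phi\in H^s$. This proves Theorem \ref{main}(1).

\subsection{H\"older Continuity}
We now work on single leaves of $\tilde B$, identified with $\mathbb{H}^2$. Let $\lambda>0$ be such that $Q(v,v)\ge\lambda\int v^2$ for all compactly supported $v$ on every such leaf. One can always take $\lambda=\inf V_\psi$.

\begin{lem}\label{agmon}
Let $0<s<\sqrt\lambda/\Lambda$ and $r\ge1$. Suppose that $Lw=\jj^*e$ on $D_{r+1}$, where $|e|\le C\eta|\jj w|+b$. If $\eta$ is small, independently of $r$, then
\[
\int_{D_1}|\jj w|^2\le C\int_{D_{r+1}}b^2e^{-2s|h|}+Ce^{-2sr}\int_{D_{r+1}\setminus D_r}w^2 .
\]
\end{lem}

\begin{proof}
Choose $s\Lambda<\theta<\theta_1<\sqrt\lambda$. Let $\chi$ be a cutoff equal to $1$ on $D_r$ and supported in $D_{r+1}$, and put $\vartheta=\chi e^{-\theta d_\psi(o,\cdot)}$. By \eqref{dilation}, $\vartheta\le Ce^{-s|h|}$. Put $v=\vartheta w$, and let $I^2=e^{-2sr}\int_{D_{r+1}\setminus D_r}w^2$. Then
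\[
Q(w,\vartheta^2w)=Q(v,v)-\int|d\vartheta|^2w^2\ge(1-\theta_1^2/\lambda)Q(v,v)-CI^2\ge C^{-1}\|\jj v\|^2-CI^2 .
\]
Since $\|\vartheta\,\jj w\|\le C(\|\jj v\|+I)$, the equation bounds the left side by
\[
C\eta(\|\jj v\|+I)^2+C\|\vartheta b\|(\|\jj v\|+I).
\]
For small $\eta$ we obtain $\|\jj v\|\le C(I+\|\vartheta b\|)$.
\end{proof}

Lift $F$ to $Y$, and regard $\jj F$ as the vector $(F,X_1F,X_2F)$, where $X_1,X_2\in\mathfrak h$ are the standard horizontal fields. Fix $y\in Y$. For $\xi\in\rr$ define a function on $\mathbb{H}^2$ by $F_\xi(h)=F(ye^\xi h)$. Let $\mathfrak L(y,U)$ be the area element of the graph divided by the hyperbolic area element of the leaf. Then
\begin{equation}\label{EL}
\int_{\mathbb{H}^2}\big\langle\partial_U\mathfrak L(ye^\xi h,\jj F_\xi),\jj\chi\big\rangle=0
\end{equation}
for all test functions $\chi$, and $\partial_U^2\mathfrak L(yh,0)$ is the integrand of $Q$.

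\begin{prop}\label{holder}
Let $1/2<s<\min\{\sqrt\lambda/\Lambda,3/2\}$. If $\eta$ is small, then $\jj F\in C^{s-1/2}(B)$, and the same holds for the higher leafwise derivatives of $F$.
\end{prop}

\begin{proof}
Let $w=F_\xi-F_0$. Subtract the equations \eqref{EL} and use \eqref{diverge}. This shows that $w$ satisfies the hypothesis of Lemma \ref{agmon} with $b=C_\psi|\xi|e^{|h|}$, on the disk $D_{r+1}$ with $|\xi|e^r=1$. Since $w$ is bounded and $s<3/2$,
\[
\int_{D_1}|\jj w|^2\le C_\psi\big(|\xi|^2e^{(3-2s)r}+e^{(1-2s)r}\big)\le C_\psi|\xi|^{2s-1}.
\]
On $D_1$ the function $w$ solves a linear elliptic equation with uniformly smooth coefficients, whose right side is $O(|\xi|)$ in every $C^m$. Interior estimates bound all derivatives of $w$ at $o$ by $C_\psi|\xi|^{s-1/2}$. Along $H$-orbits $F$ is uniformly smooth.
\end{proof}

\section{Absolute Continuity}\label{ac}

Assume $\epsilon>\Lambda^2$, and choose $1<s<s_0$. By Propositions \ref{Hs} and \ref{holder}, the second differences of $\jj F$ with step $a$ are $O(|a|^s)$ in $L^2$ and $O(|a|^{s-1/2})$ in $L^\infty$. They are therefore $O(|a|^{s-1/2+1/p})$ in $L^p$ for $p\ge2$. So $\jj F$, and with it $\Phi$, lies in $W^{1,p}$ whenever $p\ge2$ and $s-1/2+1/p>1$. We can always take $p=2$. If $\epsilon>\frac{49}{36}\Lambda^2$, we can take $s>7/6$ and $p>3$.

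\subsection{Transverse Derivatives}\label{jacobi}
From now on $\varphi$ is the projection of this new conjugacy. Take a small foliation chart $(z,c)$ on $\tilde B$. Choose coordinates $(x,t)\in\mathbb{R}^2\times\mathbb{R}$ on $\tilde M$ in which each minimal plaque $\varphi(\cdot,c)$ contains a graph $t=k(c,x)$ over a fixed disk. The tangent planes to these graphs have coordinates $(x,\Psi_x(c))$, where
\[
\Psi_x(c)=\big(k(c,x),\partial_xk(c,x)\big)\in\mathbb{R}^3 .
\]
Because $\Phi$ is a homeomorphism, each $\Psi_x$ is injective, and finitely many such families of tangent planes cover $B$. On each family, $\mu_g$ is equivalent to the image of $dx\,dc$ under $(x,c)\mapsto(x,\Psi_x(c))$.

The difference of two minimal graphs solves a homogeneous linear elliptic equation. So for each $m$, after shrinking the disk,
\[
\|k(c,\cdot)-k(c',\cdot)\|_{C^m}\le C\|k(c,\cdot)-k(c',\cdot)\|_{L^p}\le C\|\varphi(\cdot,c)-\varphi(\cdot,c')\|_{L^p}.
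\]
By the difference quotient characterization of $W^{1,p}$, the map $c\mapsto k(c,\cdot)$ is of class $W^{1,p}$ with values in the Hilbert space $H^m$ of the disk. In particular each $\Psi_x$ is in $W^{1,p}$. Moreover, for almost every $c$ the derivative $\partial_ck(c,\cdot)$ is smooth and solves the linearized equation.

The normal component $\langle\partial_t,\nu\rangle\,\partial_ck$ does not depend on the coordinates $(x,t)$. So for almost every $c\in\mathcal C$ we obtain a smooth map $N_c$ from the minimal plane labeled by $c$ to $T_c^*\mathcal C$, satisfying
\begin{equation}\label{jacobieq}
\Delta N_c=VN_c,\qquad V=-|A|^2-\Ric(\nu,\nu).
\end{equation}
These maps are $\Gamma$-equivariant. Up to a nonzero factor, $\det D\Psi_x(c)$ is the Wronskian $\det(N_c,\partial_1N_c,\partial_2N_c)$.

\subsection{Nondegeneracy}

\begin{lem}\label{rank}
For almost every $c$, the three components of $N_c$ are linearly independent.
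\end{lem}

\begin{proof}
Let $K_c$ be the space of $a\in T_c\mathcal C$ with $N_c\cdot a\equiv0$. These spaces define a measurable map $K$ from $Y$ to the set of subspaces of $\rr$, with $K(yh)=\Ad(h^{-1})K(y)$. The image of Haar measure is an $H$-invariant probability measure. By Poincar\'e recurrence it is supported on subspaces fixed by every unipotent element of $H$. The only such subspaces are $0$ and $\rr$. By Moore's ergodicity theorem \cite{Zim}, one of the two occurs almost everywhere. If it were $\rr$, then $k$ would be independent of $c$, contradicting the injectivity of $\Psi_x$.
\end{proof}

The next lemma uses that the leaves are two-dimensional; compare \cite{AN}.

\begin{lem}\label{wronskian}
Let $N=(u_1,u_2,u_3)$ be a triple of linearly independent solutions of $\Delta u=Vu$ on a connected smooth Riemannian surface, with $V$ smooth. Then $\det(N,N_1,N_2)\ne0$ almost everywhere, where $N_i=\partial_iN$.
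\end{lem}

\begin{proof}
A smooth function vanishes to infinite order at every density point of its zero set. A nonzero solution of the equation cannot vanish to infinite order \cite{Aro}. In particular $u_1\ne0$ almost everywhere.

Suppose $(N,N_1,N_2)$ has rank one on a set of positive measure. At a density point with $u_1\neq0$, the form $d(u_2/u_1)$ vanishes to infinite order. Then so does $u_2-\beta u_1$ for some constant $\beta$, a contradiction.

Suppose it has rank two on a set $Z$ of positive measure. We may work near a density point $x_0\in Z$ at which $N$ and $N_1$ are independent. Put $a=N\times N_1/|N\times N_1|$ and $b=a\times N$. Then $a\cdot N=a\cdot N_1=0$ identically, $a\cdot N_2=0$ on $Z$, and $b\cdot N_1\neq0$.

At density points of $Z$ we may differentiate these relations. The vector $\partial_ia$ is orthogonal to $a$ and to $N$, so $\partial_ia=\beta_ib$ for some numbers $\beta_i$. Moreover,
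\[
a\cdot\nabla_i\nabla_jN=-\partial_ia\cdot N_j=-\beta_i\,(b\cdot N_j).
\]
The left side is symmetric and has trace $Va\cdot N=0$. The right side has rank at most one. So both vanish, and $\beta_i=0$.

Thus $da=0$ almost everywhere on $Z$, and $a-a(x_0)$ vanishes to infinite order at $x_0$. The same is then true of the solution $a(x_0)\cdot N=(a(x_0)-a)\cdot N$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}(2) and (3)}
By the two lemmas and Fubini's theorem, for almost every $x$ we have $\det D\Psi_x\ne0$ almost everywhere. Outside a set of arbitrarily small measure, a Sobolev map agrees with a Lipschitz map having the same derivative. The area formula therefore shows that preimages of null sets under $\Psi_x$ are null. By Fubini again, $\mu_g$ is absolutely continuous.

If $p>3$, then the continuous $W^{1,p}$ map $\Psi_x$, defined on an open subset of $\mathbb{R}^3$, also sends null sets to null sets \cite{MM}. So every $\mu_g$-null set is Lebesgue null. \qed

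\section{Differentiability}\label{c1}

In this section we prove Theorem \ref{diff}(1).

\subsection{Effective Equidistribution}
Let $u_\sigma,a_r\in H$ be the unipotent and diagonal elements with $u_\sigma a_r\cdot i=\sigma+ie^{-r}$ in the upper half plane. We use the following result.

\begin{thm}[{\cite[Theorem 1.1]{LMW}}]
Let $\Gamma$ be cocompact and arithmetic. There are $A_0,\kappa_0>0$ and a Sobolev norm $\mathcal S$ with the following property. For every $y\in Y$, every large $R$ and every $T\ge R^{A_0}$, either
\[
\Big|\int_0^1\phi(yu_\sigma a_{\log T})\,d\sigma-\int_Y\phi\Big|\le\mathcal S(\phi)R^{-\kappa_0}
\]
for all smooth $\phi$, or $y$ lies within $R^{A_0}(\log T)^{A_0}T^{-1}$ of a periodic $H$-orbit of volume at most $R$.
\end{thm}

Under our hypothesis there are no periodic $H$-orbits, so we may take $R=T^{1/A_0}$. By mollification we get an exponential rate for $C^{1/2}$ test functions. For large $r$, the annulus $D_{r+1}\setminus D_r$ is covered by a fixed number of rotations of
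\[
\{\sigma+ie^{-r'}:0\le\sigma\le1,\ |r'-r|\le C\},
\]
and the area form on this set is $e^{r'}d\sigma\,dr'$. So there is $\kappa>0$ such that for all $y\in Y$, all large $r$, and all $\phi\ge0$ on $B$,
\begin{equation}\label{equi}
e^{-r}\int_{D_{r+1}\setminus D_r}\phi(yh)\le C\int_B\phi+Ce^{-\kappa r}\|\phi\|_{C^{1/2}} .
\end{equation}

\subsection{Uniform Estimates}
Fix $0<\tau\le\min\{1/50,\kappa/60\}$. For $g$ near $\gh$ we run Section \ref{sobolev} with $\psi$ equal to the projection $B\to M$ and $\omega=\log|\xi|_y$. All constants, including the $C_\psi$, are then uniform in $g$.

The contraction of Lemma \ref{iteration} produces a minimal graph $F$ over every totally geodesic plane. These graphs are the leaves of $\F_g$, by the uniqueness proved in \cite[Section 3]{Lowe}. As $g\to\gh$, the function $F$ and its leafwise derivatives tend to zero uniformly. Also $V_\psi\to2$, and $\psi^*g$ tends to the hyperbolic metric on the leaves. Since the bottom of the spectrum of $\mathbb{H}^2$ is $1/4$, we can take $\lambda\to9/4$.

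Hence, for $g$ near $\gh$, Lemma \ref{agmon} holds with $s=3/2-\tau$. Since $4/3<\sqrt2$, Propositions \ref{Hs} and \ref{holder} give, for $U=\jj F$,
\begin{equation}\label{uniform}
\|U\|_{4/3}+\|U\|_{C^{1-\tau}}\le C .
\end{equation}
For small $\rho>0$, define a function on $B$ by
\[
\Omega_\rho(y)=\sup_{\xi\in\rr,\ |\xi|\le\rho}\big|U(ye^\xi)-2U(y)+U(ye^{-\xi})\big| .
\]

\begin{lem}\label{omega}
We have $\|\Omega_\rho^2\|_{C^{1/2}}\le C$ and $\int_B\Omega_\rho^2\le C\rho^{11/5}$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{uniform}. For fixed $\xi$, the second difference has $L^2$ norm at most $C\rho^{4/3}$, by interpolation between $L^2$ and $H^2$. The ball $|\xi|\le\rho$ has a $\rho^{9/8}$-net with at most $C\rho^{-3/8}$ points. Restricting the supremum to this net changes it by at most $C\rho^{(9/8)(1-\tau)}$. So the integral is at most $C\rho^{8/3-3/8}+C\rho^{(9/4)(1-\tau)}$, and both exponents exceed $11/5$.
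\end{proof}

\subsection{Second Differences}
Fix $y\in Y$ and a small $\xi\in\rr\setminus0$. Define $r$ and $\rho$ by
\[
\rho=|\xi|e^{r+1}=e^{-\kappa r/3},
\]
and let $w=F_\xi-2F_0+F_{-\xi}$. Take the second difference of the equations \eqref{EL}. Taylor's formula, \eqref{diverge} and \eqref{uniform} show that $w$ satisfies the hypothesis of Lemma \ref{agmon} on $D_{r+1}$, with
\[
b=C\big(|\xi|e^{|h|}\big)^{2-2\tau}.
\]
With $s=3/2-\tau$ we have
\[
\int_{D_{r+1}}b^2e^{-2s|h|}\le Ce^{(2\tau-2)r}\rho^{4-4\tau}.
\]
By \eqref{diverge}, $|w(h)|\le\Omega_\rho(yh)$ on $D_{r+1}$. So \eqref{equi} and Lemma \ref{omega} give
\[
e^{-2sr}\int_{D_{r+1}\setminus D_r}w^2\le Ce^{(2\tau-2)r}\big(\rho^{11/5}+\rho^3\big).
\]
Put $\beta=\kappa/(60+20\kappa)$. Lemma \ref{agmon} now yields
\[
\int_{D_1}|\jj w|^2\le C|\xi|^2e^{2\tau r}\rho^{1/5}\le C|\xi|^2e^{-\kappa r/30}\le C|\xi|^{2+2\beta}.
\]
On $D_1$ the function $w$ solves a linear elliptic equation whose right side is $O(|\xi|^{2-2\tau})$ in $C^1$, by Proposition \ref{holder}. So the 2-jet of $w$ at $o$ is $O(|\xi|^{1+\beta})$.

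Let $\hat U$ be the leafwise 2-jet of $F$. We have shown that $\hat U$ has second differences $O(t^{1+\beta})$ along each one-parameter group $e^{t\xi}$ with $\xi\in\rr$, $|\xi|=1$. It is therefore uniformly $C^{1+\beta}$ along these flows, and the same is true along $\mathfrak h$. In particular $\hat U$ is Lipschitz.

Let $X$ be a member of a basis of $\mathfrak g$ adapted to $\mathfrak h\oplus\rr$. Comparing $X\hat U$ with its difference quotient of step $t$ gives
\[
|X\hat U(y)-X\hat U(y')|\le Ct^\beta+Cd(y,y')/t .
\]
Optimizing in $t$, we find that $\hat U$ is bounded in $C^{1+\alpha}$ with $\alpha=\beta/(1+\beta)$, uniformly in $g$. Since $\hat U\to0$ uniformly as $g\to\gh$, interpolation gives
\begin{equation}\label{c1small}
\|\hat U\|_{C^1}\to0\qquad\text{as }g\to\gh .
\end{equation}
Here $\Theta(y,0)=y$ in \eqref{theta}. So $\Phi$ is $C^{1+\alpha}$ and $C^1$-close to the identity, and is therefore a diffeomorphism. This proves Theorem \ref{diff}(1). \qed

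\section{Rigidity of Smooth Foliations}\label{smooth}

We now prove Theorem \ref{diff}(2). Work on the bundle of oriented $g$-orthonormal frames $(e_1,e_2,\nu)$, and put $e=(e_1-ie_2)/\sqrt2$. A function has \emph{weight $m$} if it is multiplied by $e^{im\theta}$ when $e$ is multiplied by $e^{i\theta}$.

Let $A=\nabla\nu$ be the second fundamental form of the leaf of $\F_g$ tangent to $\nu^\perp$, and let $q=A(e,e)$. This is a function of weight $2$, and it is $C^5$ by hypothesis. Since $A\circ\Phi$ is a smooth function of $(y,\hat U)$, \eqref{c1small} shows that $\|q\|_{C^1}\to0$ as $g\to\gh$.

Let $Z$ be the horizontal lift of $\bar e$. Let $\Xi$ be the complex vertical field with
\[
\Xi\nu=\bar e,\qquad\Xi e=-\nu,\qquad\Xi\bar e=0 .
\]
Both fields lower the weight by one, and they commute because $\Xi\bar e=0$. Minimality gives $A\bar e=\bar qe$. So covariant differentiation along the leaves in the direction $\bar e$ is $\mathcal D=Z+\bar q\,\bar\Xi$, and the Codazzi equation reads
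\begin{equation}\label{codazzi}
Zq+\bar q\,\bar\Xi q=\Ric(\nu,e).
\end{equation}

Since $\Xi^2\nu=0$ and $\Xi^3e=0$, the operator $\Xi^4$ annihilates the right side. So $v=\Xi^4q$, which has weight $-2$, satisfies
\[
\mathcal Dv=-\bar q\,[\Xi^4,\bar\Xi]q-\sum_{i=1}^4\binom4i(\Xi^i\bar q)(\Xi^{4-i}\bar\Xi q).
\]
The commutator $[\Xi,\bar\Xi]$ is a scalar on each weight, so the first term is a multiple of $\bar q\,\Xi^3q$. Let $\|q\|_*$ be the $L^2$ norm of the vertical derivatives of $q$ of order at most four. Moser's product inequality on each fiber $SO(3)$ gives
\begin{equation}\label{upper}
\|\mathcal Dv\|_{L^2}\le C\|q\|_{C^1}\|q\|_* .
\end{equation}

On the other hand, integration by parts along leaves is valid for $\mu_g$, whose density is nearly constant. For sections of weight $-2$, the Bochner formula is
\[
\int|\mathcal Dv|^2d\mu_g=\int|\bar{\mathcal D}v|^2d\mu_g-2\int K|v|^2d\mu_g ,
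\]
where $K\le-1/2$ is the Gauss curvature of the leaves. Thus $\|v\|_{L^2}\le C\|\mathcal Dv\|_{L^2}$.

A function of weight $2$ on $SO(3)$ involves only the representations of dimension $2\ell+1$ with $\ell\ge2$. On the $\ell$-th one, $\Xi^4$ maps weight $2$ to weight $-2$ and multiplies norms by a fixed multiple of $(\ell-1)\ell(\ell+1)(\ell+2)$. Hence $\|q\|_*\le C\|v\|_{L^2}$.

Together with \eqref{upper} this gives $\|q\|_*\le C\|q\|_{C^1}\|q\|_*$. So $q=0$ when $g$ is close to $\gh$. By \eqref{codazzi}, $\Ric(\nu,e)=0$ in every frame, so $g$ is Einstein. In dimension three it therefore has constant curvature. \qed

\section{Examples where Theorem \ref{diff} Cannot Apply}\label{examples}

We prove Theorem \ref{obstruction}. Let $\Sigma$ be a closed leaf of $\F$. Choose a small ball in $M$ that meets the image of $\Sigma$ in a single disk. In Fermi coordinates on this ball, $\gh=dt^2+\cosh^2t\,g_\Sigma$. Let $\chi\ge0$ be a bump function supported in the ball and not identically zero on the disk. For small $\delta>0$, put
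\[
g=dt^2+(1+\delta t^2\chi)\cosh^2t\;g_\Sigma .
\]
Then $\Sigma$ remains totally geodesic, with the same induced metric, and along it
\[
V=-\Ric(\nu,\nu)=2+2\delta\chi .
\]
We recall from \cite[Section 3]{Lowe} that $\F_g$ exists for small $\delta$. Each totally geodesic plane is at finite distance from exactly one properly embedded minimal plane, and planes with disjoint boundary circles correspond to disjoint minimal planes.

Suppose that a $C^1$ diffeomorphism homotopic to the identity takes $\F$ to $\F_g$. Its lift moves points a bounded distance, so it induces this same correspondence of planes. The graph functions $k(c,x)$ of Section \ref{jacobi} are then $C^1$, and $\partial_ck\ne0$. Let $c$ label a lift $\tilde\Sigma\cong\mathbb{H}^2$ of $\Sigma$. We obtain a nowhere zero, $\pi_1(\Sigma)$-equivariant solution
\[
N:\mathbb{H}^2\to T_c^*\mathcal C=(\mathbb{R}^{2,1})^*
\]
of \eqref{jacobieq}.

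Moving $c$ in a timelike direction moves its boundary circle off itself, and so moves the minimal plane to one side. With a suitable choice of time orientation, $N\cdot a\ge0$ for every future timelike vector $a$. Let $X:\mathbb{H}^2\to\mathbb{R}^{2,1}$ be the hyperboloid embedding. It is equivariant and satisfies $\Delta X=2X$. Since $X$ is future timelike and $N\ne0$, we have $N\cdot X>0$.

The 1-form $dN\cdot X-N\cdot dX$ descends to $\Sigma$. Integrating its divergence gives
\[
0=\int_\Sigma(V-2)\,N\cdot X=2\delta\int_\Sigma\chi\,N\cdot X>0,
\]
a contradiction. \qed

\end{document}
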